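\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Sf}{\mathcal{S}^{\mathrm{fin}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Fin}{Fin}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Pol}{Pol}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\PConf}{PConf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\sgn}{sgn}

\title{Sylow theorems for Taylor towers\\ and the complexity of finding one root}
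\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
An algorithm that approximates a root of every complex polynomial of degree $n$ has to branch. How often? Vassiliev answered this when $n$ is a prime power. We determine the answer up to an additive error of at most $4$ for all cube-free $n$ and for a set of $n$ of density one, and up to a factor of essentially $4/3$ for every $n$. For almost all $n$ it lies between $P-1$ and $P+3$, where $P$ is the largest prime factor of $n$. The upper bound comes from a Sylow theorem for Goodwillie towers, modelled on the Sylow theorem of Prasma and Schlank for $\infty$-groups. The lower bound comes from an unstable obstruction, which shows that Vassiliev's lower bound is not asymptotically sharp.
\end{abstract}

\section{Introduction}

The roots of a polynomial cannot be chosen continuously in its coefficients. Smale \cite{Sm} turned this fact into a measure of complexity. An \textbf{algorithm} is a finite tree whose nodes either perform arithmetic operations on real numbers or branch according to an inequality, and its \textbf{topological complexity} is the number of branching nodes. He bounded the complexity of approximating all roots from below by the genus, in the sense of Schwarz \cite{Sc}, of the covering by orderings of the roots, minus one.

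Vassiliev \cite{Va1} computed this genus for prime power degrees. Other degrees were studied by De Concini, Procesi and Salvetti \cite{DPS} and by Arone \cite{Ar}. Two recent preprints \cite{G1,G2} compute it in every degree, by working one prime at a time within the range of the Freudenthal suspension theorem.

Less is known if one asks for a \emph{single} root. Consider algorithms whose input is a monic complex polynomial of degree $n\geq 2$ with coefficients of modulus at most $1$, and whose output is at distance less than $\eps$ from some root. Let $\tau_1(n)$ be their least topological complexity for all small $\eps$. If $q(n)$ is the largest prime power dividing $n$, then Vassiliev's bounds \cite{Va1,Va2} are
$$q(n)-1\leq \tau_1(n)\leq n-1 .$$
They settle the case of prime powers, and we know of no better general bounds in the literature. For $n=30030$ they give $12\leq\tau_1(n)\leq 30029$.

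Where in this range does the truth lie? To get near the lower end one must construct a section of a fibration whose fibre has connectivity about $q(n)$, over a base of dimension at least $n-1$. This is far outside the stable range. We show that a reduction to one prime at a time is still possible, and that it carries a correction term.

\begin{defn}\label{d:numbers}
For a prime $p$ write $n=q_pr_p$, where $q_p$ is a power of $p$ and $p\nmid r_p$. Let $h_p\geq 0$ be the largest $h$ with $1+p+\dots+p^h\leq r_p$. Put
$$\kappa_p=\begin{cases} q_p& r_p<p\\ q_p+q_p/p& r_p>p,\end{cases}
\qquad
\lambda_p=q_p\Big(1+\frac1p+\dots+\frac1{p^{h_p}}\Big),$$
and let $\kappa(n)$ and $\lambda(n)$ be the maxima of these numbers over the primes $p\mid n$.
\end{defn}

\begin{thm}\label{t:main}
For every $n\geq 2$,
$$\kappa(n)-1\ \leq\ \tau_1(n)\ \leq\ \lceil\lambda(n)\rceil+1 .$$
In particular:
\begin{enumerate}
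\item Let $P$ be the largest prime factor of $n$. Then $P-1\leq\tau_1(n)\leq P+3$ for all square-free $n$, and for all $n$ outside a set of density zero.
\item If $n$ is cube-free then $\kappa(n)-1\leq\tau_1(n)\leq\kappa(n)+3$.
\item For every $n$ we have $\kappa(n)-1\leq \tau_1(n)<\frac43\kappa(n)+2$.
\item If $n=3\cdot 2^a$ with $a\geq 2$ then $|\tau_1(n)-\frac32q(n)|\leq 1$.
\end{enumerate}
\end{thm}

For instance $13\leq\tau_1(30030)\leq 16$. The theorem does not give the exact value of $\tau_1(n)$. Moreover, when a high prime power with a large cofactor dominates, we do not know whether $\kappa(n)$ or $\lambda(n)$ is the right order of growth.

The method is taken from Prasma and Schlank \cite{PS}. They build a Sylow map into a finite $\infty$-group by climbing its Postnikov tower. At each stage they keep the $p$-part of the homotopy group, and the $k$-invariant lifts uniquely because a $p$-space has no cohomology with coprime coefficients. We run this argument with the following replacements.
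\begin{center}
\begin{tabular}{l|l}
Postnikov tower & Taylor tower depending on a finite set\\
$p$-group & functor generated on sets of size at most $m$\\
group of order prime to $p$ & functor vanishing on sets of size at most $m$
\end{tabular}
\end{center}
The finite set will be the set of roots. After passing to the Sylow tower, each obstruction involves only a few roots at a time, and configurations of few points in the plane have small cohomological dimension. As in the fixed point lemma of \cite{PS}, we obtain the desired section by finding one in the Sylow object. The stable part of the argument is the familiar transfer along coverings of degree prime to $p$, as in \cite{Oz,G1,G2}.

\subsection{Organisation}
In Section~\ref{s:pre} we translate algorithms into sections of a diagram of joins and collect cohomological estimates. Section~\ref{s:k} concerns $k$-invariants of Taylor towers. Its main result, Proposition~\ref{p:lift}, is our substitute for coprime vanishing. The Sylow theorem is proved in Section~\ref{s:sylow}. In Section~\ref{s:app} we deduce the upper bound and then prove the lower bound, which uses only Section~\ref{s:pre}.

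\section{Preliminaries}\label{s:pre}

We write $\Sc$ and $\Sp$ for the $\infty$-categories of spaces and spectra, and $\Sf$ for that of finite unbased spaces. Limits and colimits are homotopy limits and colimits. The category of finite sets is $\Fin$. Both $\Sf$ and $\Fin$ contain $\emptyset$. For a finite set $U$ we use the following constructions, all functorial in $U$.
\begin{itemize}
\item $Y_k(U)$ is the join of $k+1$ copies of $U$. It is $(k-1)$-connected if $U\neq\emptyset$.
\item $\Delta_m(U)$ is the nerve of the poset of non-empty subsets of size at most $m\leq\infty$. It is the subdivided $(m-1)$-skeleton of the simplex on $U$.
\item $U^{(j)}$ is the pointed set obtained from $(U^j)_+$ by sending all non-injective tuples to the base point.
\end{itemize}
Sending a face of the join to the set of elements occurring in it gives a natural map $Y_k\to\Delta_{k+1}$. We write $\ZZ[X]$ for the free simplicial abelian group on $X$.

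Let $\PConf_j$ and $\Conf_j$ be the spaces of ordered and unordered configurations of $j\geq1$ points in $\CC$. Let $V_j$ be the flat bundle on $\Conf_j$ given by the reduced real permutation representation. We use the following classical facts; see \cite{Va2} and \cite{BZ}.

\begin{thm}\label{t:conf}
Both spaces have the homotopy type of complexes of dimension $j-1$. For $j\geq2$ the groups $H^*(\Conf_j;\ZZ^{\sgn})$ are finite. The group $H^{j-1}(\Conf_j;\ZZ^{\sgn})$ is generated by the Euler class of $V_j$. It has order $p$ if $j$ is a power of a prime $p$, and is trivial otherwise.
\end{thm}

\subsection{The diagram of roots}

Let $\Pol\cong\CC^n$ be the space of monic polynomials of degree $n$. An \textbf{$\eps$-root} on a subset of $\Pol$ is a continuous function whose value at $f$ is at distance less than $\eps$ from a root of $f$. The following reformulation goes back to Smale and Vassiliev.

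\begin{lem}\label{l:cover}
We have $\tau_1(n)\leq k$ if and only if, for every $\eps>0$, the unit polydisc in $\Pol$ is covered by $k+1$ relatively open sets carrying $\eps$-roots. The same then holds for every compact subset of $\Pol$.
\end{lem}

\begin{proof}
A tree with $k$ branchings has $k+1$ leaves. The output at a leaf is a rational function, and it is an $\eps$-root on an open set containing the inputs which reach that leaf.

Conversely, let $\phi_0,\dots,\phi_k$ be a partition of unity subordinate to such a cover, and put $\eta=1/(k+1)$. Choose real polynomials $g_i$ with $|g_i-\phi_i|<\eta/4$ on the polydisc. Take the first $i<k$ with $g_i\geq\eta/2$, or $i=k$ if there is none. This uses $k$ branchings, and the input then lies in the support of $\phi_i$. Output a polynomial approximation of the given $\eps$-root on that support. The error is less than $2\eps$.

The last claim follows by rescaling the variable.
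\end{proof}

Choose a triangulation of the sphere $\Pol\cup\{\infty\}$ in which $\infty$ is a vertex and each stratum of polynomials with prescribed root multiplicities is a union of open simplices. Such triangulations exist \cite[\S9.2]{BCR}, and we call them \textbf{admissible}. Let $\K$ be the poset of simplices other than the vertex $\infty$, with an arrow from each simplex to its faces.

Let $T(\sigma)$ be the set of continuous root functions on the open simplex $\sigma$. It is non-empty and has at most $n$ elements. A root function extends continuously to the boundary away from $\infty$, since its set of cluster values at a boundary point is finite and connected. Restriction to faces therefore defines a functor
$$T:\K\longrightarrow\Fin,$$
all of whose maps are surjective. For a functor $\Phi$ on $\Fin$ with values in spaces or spectra, put
$$\Gamma\Phi=\lim_{\sigma\in\K}\Phi(T(\sigma)).$$
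Its points are called \textbf{sections} of $\Phi$. Since $\K$ is a finite poset, $\Gamma$ commutes with all colimits of spectra, and with smashing with a fixed spectrum.

\begin{pro}\label{p:sections}
We have $\tau_1(n)\leq k$ if and only if $\Gamma Y_k\neq\emptyset$ for every admissible triangulation.
\end{pro}

\begin{proof}
Regard $|\K|$ as a subcomplex of the barycentric subdivision, so that it is a compact subset of $\Pol$. Let $B(\sigma)=|\K_{/\sigma}|$ be the closed dual block of $\sigma$. By the Bousfield--Kan formula, a section is a family of maps $B(\sigma)\to Y_k(T(\sigma))$ natural in $\sigma$. In join coordinates this consists of continuous functions $t_0,\dots,t_k\geq0$ on $|\K|$ with sum $1$, together with locally constant functions
$$a_i(-,\sigma):B(\sigma)\cap\{t_i>0\}\longrightarrow T(\sigma)$$
compatible with passing to faces.

Suppose $\tau_1(n)\leq k$. A polynomial $f\in B(\sigma)$ lies in an open simplex $\rho$ having $\sigma$ as a face, so each of its roots determines an element of $T(\sigma)$. This assignment is continuous on the compact space of pairs $(f,\text{root})$, because it is constant on the graph of each root function over $\bar\rho\cap B(\sigma)$. Hence for small $\eps$, and all $\sigma$, roots of $f$ with different images in $T(\sigma)$ are more than $2\eps$ apart. Cover $|\K|$ as in Lemma~\ref{l:cover}. The $\eps$-roots then determine the $a_i$, and a partition of unity gives the $t_i$.

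Conversely, fix $\eps>0$. Subdivide until the closed simplices meeting the unit polydisc $C$ avoid $\infty$, and root functions vary by less than $\eps$ on each of them. Then $C\subseteq|\K|$. Take a section and fix $i$. For a vertex $v$ and a root $z\in T(v)\subseteq\CC$, consider the compact set
$$C_{v,z}=\{f\in C\cap B(v):\ t_i(f)\geq 1/(k+1),\ a_i(f,v)=z\}.$$
The constant $z$ is an $\eps$-root on it. If $C_{v,z}$ meets $C_{v',z'}$, then $z$ and $z'$ are values of one root function on the simplex spanned by $v$ and $v'$, so $|z-z'|<\eps$.

Enlarge the $C_{v,z}$ to open sets with the same two properties, and average the constants $z$ by a partition of unity. This gives a $2\eps$-root on a neighbourhood of $C\cap\{t_i\geq1/(k+1)\}$. These $k+1$ sets cover $C$, and Lemma~\ref{l:cover} applies.
\end{proof}

From now on we fix an arbitrary admissible triangulation.

\begin{lem}\label{l:duality}
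For $0\leq j\leq n$ we have
$$\lim\nolimits^i_\K\tilde\ZZ[T^{(j)}]\cong H^i(\PConf_j;\ZZ),\qquad
\lim\nolimits^i_\K\big(\tilde\ZZ[T^{(j)}]\otimes_{\Sigma_j}\ZZ^{\sgn}\big)\cong H^i(\Conf_j;\ZZ^{\sgn}).$$
In particular $\Gamma$ takes a constant functor to spectra to its value, and $\Gamma\Sigma^\infty U^{(j)}$ is $(1-j)$-connective for every $j\geq1$.
\end{lem}

\begin{proof}
The dual block $B(\sigma)$ is the cone on a homology sphere of dimension $2n-\dim\sigma-1$. Filter $|\K|$ by the dimension of dual blocks, as in the proof of Poincar\'e duality. This shows that for any functor $M$ from $\K$ to abelian groups, $\lim^*M$ is computed by the complex with $\bigoplus_{\dim\sigma=2n-i}M(\sigma)$ in degree $i$ and with the simplicial boundary as differential.

For $M=\tilde\ZZ[T^{(j)}]$ this is the cellular complex computing the Borel--Moore homology $H^{BM}_{2n-i}$ of
$$\{(f,z_1,\dots,z_j):\ z_1,\dots,z_j\text{ are distinct roots of }f\}.$$
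Dividing $f$ by $\prod(z-z_l)$ identifies this space with $\PConf_j\times\CC^{n-j}$, a complex manifold of dimension $n$. Poincar\'e duality gives the first isomorphism. The second is obtained in the same way on the quotient by $\Sigma_j$.

The last claims follow from Theorem~\ref{t:conf} and the Hurewicz theorem. For $j>n$ the diagram $T^{(j)}$ is trivial.
\end{proof}

\subsection{Functors of bounded degree}

For $\Phi:\Fin\to\Sp$ and $m\geq0$, let $\Lambda_m\Phi$ be the left Kan extension of the restriction of $\Phi$ to sets of size at most $m$. Every map of sets factors through its image, so by cofinality
\begin{equation}\label{e:lan}
\Lambda_m\Phi(U)=\operatorname*{colim}_{U'\subseteq U,\ |U'|\leq m}\Phi(U').
\end{equation}

\begin{defn}
The functor $\Phi$ has \textbf{degree $\leq m$} if $\Lambda_m\Phi\to\Phi$ is an equivalence. It is \textbf{$m$-negligible} if it vanishes on sets of size at most $m$.
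\end{defn}

The cofibre of $\Lambda_m\Phi\to\Phi$ is $m$-negligible. By adjunction, the space of maps from a functor of degree $\leq m$ to an $m$-negligible one is contractible. These statements also hold for functors depending on a further variable.

The functors of degree $\leq m$ are generated under colimits and desuspensions by the $\Sigma^\infty_+U^j$ with $0\leq j\leq m$. Hence degrees add under smash products.

\begin{lem}\label{l:conn}
If $\Phi$ takes $c$-connective values and $m\geq1$, then $\Gamma\Lambda_m\Phi$ is $(c-m+1)$-connective.
\end{lem}

\begin{proof}
The functor $\Lambda_0\Phi$ is constant, so $\Gamma\Lambda_0\Phi$ is $c$-connective. For $j\geq 1$ let $\Psi=\Lambda_j\Phi/\Lambda_{j-1}\Phi$ and $C_j=\Psi(\{1,\dots,j\})$. By \eqref{e:lan}, $C_j$ is $c$-connective.

Consider the evaluation map $(\Sigma^\infty_+U^j\wedge C_j)_{h\Sigma_j}\to\Psi(U)$. The non-injective tuples form $\Lambda_{j-1}$ of its source, and $\Psi$ is $(j-1)$-negligible. So it induces a map
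$$(\Sigma^\infty U^{(j)}\wedge C_j)_{h\Sigma_j}\longrightarrow\Psi(U).$$
Both sides have degree $\leq j$ and the map is an equivalence for $|U|\leq j$, so it is an equivalence. By Lemma~\ref{l:duality}, $\Gamma\Psi$ is $(c-j+1)$-connective. Now induct on $j\leq m$.
\end{proof}

Let $A_m$ be the cofibre of $\Sigma^\infty_+\Delta_m\to S^0$, where $S^0$ is the sphere spectrum. Thus $A_0=S^0$, while $A_\infty$ is $S^0$ on the empty set and zero elsewhere. By \eqref{e:lan}, $A_m=\Lambda_mA_\infty$.

Put $G_m=\pi_0\Gamma\ZZ[\Delta_m]$, and let $\deg:G_m\to\ZZ$ be induced by the augmentation. List the root functions on $\sigma$ with multiplicity as $z_1,\dots,z_n$. For $1\leq j\leq n$ the sum of vertices
$$b_j=\sum_{I\subseteq\{1,\dots,n\},\ |I|=j}\big[\{z_i:i\in I\}\big]\ \in\ \ZZ[\Delta_j(T(\sigma))]$$
is strictly natural in $\sigma$. For $m\geq j$ it defines an element of $G_m$ with $\deg b_j=\binom nj$.

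\begin{lem}\label{l:cycles}
Let $p$ be any prime and $q=q_p$.
\begin{enumerate}
\item For $m\geq1$, $\Gamma A_m$ is a finite spectrum which is rationally trivial.
\item If $1\leq m<q$ then $\deg(G_m)\subseteq p\ZZ$. If $q\leq m<pq$ then $\deg$ is an isomorphism after localisation at $p$.
\item For every $c\geq0$, the map of $\K$-diagrams $A_c(T)\to A_{c+q}(T)$ is null after localisation at $p$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{l:duality}, the finite spectrum $\Gamma\Sigma^\infty_+\Delta_1$ has homology $\ZZ$ in degree $0$. The element $b_1$ generates it, because its coefficients on top-dimensional simplices equal $1$.

For $j\geq2$, the reduced homology of $\Delta_j/\Delta_{j-1}$ is $\tilde\ZZ[U^{(j)}]\otimes_{\Sigma_j}\ZZ^{\sgn}$, placed in degree $j-1$. Therefore
$$H_i\big(\Gamma\Sigma^\infty(\Delta_j/\Delta_{j-1})\big)\cong H^{j-1-i}(\Conf_j;\ZZ^{\sgn})$$
for $j\leq n$, and these groups vanish for $j>n$. Together with Theorem~\ref{t:conf} and $\deg b_1=n$, this proves (1). It also shows that $\Gamma\Sigma^\infty_+\Delta_m$ is connective, so its $\pi_0$ is $G_m$.

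The same computation shows that the index of $\ZZ_{(p)}b_1$ in $G_m\otimes\ZZ_{(p)}$ divides the largest power of $p$ not exceeding $m$. Since $\deg b_1=qr_p$, the first claim of (2) follows. If $q\leq m<pq$, this index divides $q$. The map $\deg$ is then $p$-locally onto, since $\binom nq$ is prime to $p$. So the index equals $q$ times the order of the $p$-local kernel, and that kernel is zero.

For (3), the class $b_q\in\pi_0\Gamma\Sigma^\infty_+\Delta_q$ shows that $\binom nq$ times the map $A_0(T)\to A_q(T)$ is null. The functor $A_q\wedge A_c$ has degree $\leq c+q$, so its map to $A_\infty\wedge A_\infty=A_\infty$ lifts uniquely to $A_{c+q}$. By uniqueness of such lifts, the map in question factors as
$$A_c=A_0\wedge A_c\longrightarrow A_q\wedge A_c\longrightarrow A_{c+q}.\qedhere$$
\end{proof}

\section{The $k$-invariants of a Taylor tower}\label{s:k}

We need Goodwillie calculus without base points, since the existence of a point is what we are trying to prove. We first recall the facts we use, and then bound the degree of a $k$-invariant.

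For a functor $F$ from $\Sf$ to spaces or spectra, let $P_wF$ be its $w$-excisive approximation \cite[\S1]{Go}. It is built from the values of $F$ on joins with non-empty finite sets. The functor $P_w$ is left adjoint to the inclusion of the $w$-excisive functors, and it preserves finite limits. It commutes with restriction to based spaces, and depends only on the values of $F$ on highly connected spaces. We call $F$ \textbf{reduced} if $F(*)\simeq *$.

For $J\in\Sf$ let $\tilde J$ be the fibre of $\Sigma^\infty_+J\to S^0$. Then $\tilde\emptyset=S^{-1}$ and $\widetilde{X*J}=\Sigma\tilde X\wedge\tilde J$. By \cite[\S\S2--4]{Go}, every $w$-homogeneous functor from $\Sf$ to based spaces is canonically $\Omega^\infty$ of one with values in spectra. The latter are determined by their restrictions to based spaces, and have the form
$$J\longmapsto(\partial\wedge\tilde J^{\wedge w})_{h\Sigma_w}$$
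for a unique spectrum $\partial$ with $\Sigma_w$-action.

\begin{thm}[\cite{Go,ABFJ}]\label{t:principal}
For a reduced functor $F:\Sf\to\Sc$ and $w\geq1$ there is a fibre sequence, natural in $F$,
$$P_wF\longrightarrow P_{w-1}F\longrightarrow\Omega^\infty\Sigma D_wF,
\qquad D_wF(J)=(\partial_wF\wedge\tilde J^{\wedge w})_{h\Sigma_w}.$$
\end{thm}

We call the second map the \textbf{$w$-th $k$-invariant}. Let us indicate why $F$ need not be based. The Blakers--Massey theorem of \cite{ABFJ} says that the pushout square of a $P_a$-equivalence and a $P_b$-equivalence becomes cartesian after applying $P_{a+b+1}$. This can be checked after restriction to based $J$. Apply it to $P_wF\to P_{w-1}F$ and $P_wF\to*$. The pushout is based by the cone point, and its $P_w$ is $w$-homogeneous.

We shall also use the following three results.

\begin{thm}\label{t:calculus}\
\begin{enumerate}
\item \textup{(\cite{Jo,Go})} The spectrum $\partial_w\Id$ is a finite wedge of spheres of dimension $1-w$. If $X$ is simply connected, the connectivity of $X\to P_w\Id(X)$ tends to infinity with $w$.
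\item \textup{(\cite[\S3]{AM})} Let $X$ be an odd sphere. Then $D_w\Id(X)$ is $p$-locally trivial unless $w$ is one of $1,p,p^2,\dots$.
\item \textup{(The chain rule, \cite{AC})} For a reduced functor $F$ from based finite spaces to based spaces, the symmetric sequence $\partial_*(\Sigma^\infty F)$ is naturally equivalent to the bar construction $B(\partial_*\Sigma^\infty,\partial_*\Id,\partial_*F)$.
\end{enumerate}
\end{thm}

Put
$$L_w=D_w\Id(\emptyset)=\big(\partial_w\Id\wedge(S^{-1})^{\wedge w}\big)_{h\Sigma_w}.$$
This spectrum is bounded below and of finite type. By the Thom isomorphism for complex representations of $\Sigma_w$, its homology is a shift of that of $D_w\Id(S^3)$. Hence
\begin{equation}\label{e:AM}
(L_w)_{(p)}\simeq0\quad\text{unless $w$ is a power of $p$.}
\end{equation}

We now let the functor depend on a finite set. Fix an integer $W\geq1$.

\begin{defn}
A \textbf{tower} is a functor $\GG:\Fin\times\Sf\to\Sc$ such that each $\GG(U,-)$ is reduced and $W$-excisive. The operations $P_w$, $D_w$ and $\partial_w$ refer to the second variable, while degree and $\Lambda_m$ refer to the first. We write $\Gamma\GG$ for $\Gamma(\GG(-,\emptyset))$.
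\end{defn}

\begin{defn}
A \textbf{type} is a function $m$ from the positive integers to themselves with $m(a)+m(b)\leq m(a+b)$. A tower $\HH$ \textbf{has type $m$} if $\partial_w\HH$ has degree $\leq m(w)$ for all $w$. We put $m^-(1)=0$ and
$$m^-(w)=\max_{0<a<w}\big(m(a)+m(w-a)\big)\qquad(w\geq2).$$
\end{defn}

\begin{pro}\label{p:lift}
Let $\HH$ be a tower of type $m$, and let $D:\Fin\times\Sf\to\Sp$ be $w$-homogeneous in the second variable. Then
$$\Map(\HH,\Omega^\infty\Lambda_{m(w)}D)\longrightarrow\Map(\HH,\Omega^\infty D)$$
is an equivalence. If $\HH$ is $(w-1)$-excisive, the same holds with $m^-(w)$ in place of $m(w)$.
\end{pro}

\begin{proof}
By \eqref{e:lan}, $\Lambda_cD$ is again $w$-homogeneous for every $c$. For any $w$-excisive $D'$ we have
$$\Map(\HH,\Omega^\infty D')\simeq\Map(P_w\Sigma^\infty_+\HH,D').$$
Since $D/\Lambda_cD$ is $c$-negligible, it suffices to show that $P_w\Sigma^\infty_+\HH$ has degree $\leq m(w)$, respectively $\leq m^-(w)$.

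Its zeroth layer is the constant functor $S^0$, which has degree $0$. Let $1\leq v\leq w$. By the chain rule, $\partial_v(\Sigma^\infty\HH)$ is the realisation of a simplicial functor on $\Fin$ whose terms are wedges of functors
$$C\wedge\partial_{v_1}\HH\wedge\dots\wedge\partial_{v_s}\HH,\qquad v_1+\dots+v_s=v,$$
with $C$ a constant spectrum. Such a functor has degree $\leq\sum m(v_i)\leq m(w)$, and hence so does the $v$-th layer.

If $\HH$ is $(w-1)$-excisive, the terms with $s=1$ and $v=w$ vanish. All the other terms have degree $\leq m^-(w)$.
\end{proof}

\section{Sylow theorems for towers}\label{s:sylow}

\subsection{Basic notions}

In \cite{PS}, a map of finite $\infty$-groups is called $p$-Sylow if it picks out a $p$-Sylow subgroup in each homotopy group. It is proved there that such maps exist, that every map from a $p$-$\infty$-group factors through one, and that any two are conjugate. For us, the part of the Sylow subgroup of an abelian group is played by $\Lambda_m\Phi\to\Phi$.

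\begin{defn}
Let $m$ be a type. A map of towers $\PP\to\GG$ is an \textbf{$m$-Sylow map} if, for each $w$, it identifies $D_w\PP\to D_w\GG$ with $\Lambda_{m(w)}D_w\GG\to D_w\GG$.
\end{defn}

The source of an $m$-Sylow map has type $m$.

\subsection{Factorisation through a Sylow map}

\begin{thm}\label{t:sylow}
Let $\GG$ be a tower and $m$ a type.
\begin{enumerate}
\item There is an $m$-Sylow map $\PP\to\GG$.
\item If $\HH$ has type $m$, every map $\HH\to\GG$ factors through $\PP$, and the space of factorisations is contractible.
\item Any two $m$-Sylow maps into $\GG$ are equivalent over $\GG$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) We construct $m$-Sylow maps $\PP_w\to P_w\GG$ with $\PP_w$ a $w$-excisive tower, starting from $\PP_0=*$. Given $\PP_{w-1}$, Proposition~\ref{p:lift} lifts the composite
$$\PP_{w-1}\longrightarrow P_{w-1}\GG\longrightarrow\Omega^\infty\Sigma D_w\GG$$
to $\Omega^\infty\Sigma\Lambda_{m(w)}D_w\GG$. Let $\PP_w$ be the fibre of the lift. It is reduced and $w$-excisive, and it maps to $P_w\GG$ by Theorem~\ref{t:principal}.

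As $P_{w-1}$ preserves fibres and annihilates $w$-homogeneous functors, $P_{w-1}\PP_w\simeq\PP_{w-1}$. On based spaces, the fibre of $\PP_w\to\PP_{w-1}$ is $\Omega^\infty\Lambda_{m(w)}D_w\GG$, with its canonical map to $\Omega^\infty D_w\GG$. This identifies the $w$-th layer. Take $\PP=\PP_W$.

(2) Let $\PP\to\GG$ be any $m$-Sylow map. Apply $\Map(\HH,-)$ to the fibre sequences of Theorem~\ref{t:principal} for $\PP$ and $\GG$. The map on bases is an equivalence by Proposition~\ref{p:lift}. By induction on $w$, the map $\Map(\HH,P_w\PP)\to\Map(\HH,P_w\GG)$ is an equivalence. The case $w=W$ is the claim.

(3) This follows from the universal property in (2).
\end{proof}

One feature has no counterpart for groups. The Sylow subgroup of a trivial group is trivial, but a tower which is trivial on all non-empty sets can have a non-trivial Sylow tower. This is the source of the correction terms in Definition~\ref{d:numbers}.

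\begin{example}\label{x:E}
Let $\EE(U,J)=P_W\Id(\Delta_\infty(U)*J)$. This is contractible for $U\neq\emptyset$, and is $P_W\Id(J)$ for $U=\emptyset$. Its layers are $A_\infty(U)\wedge D_w\Id(J)$. If $\EE^m\to\EE$ denotes the $m$-Sylow map, then
$$D_w\EE^m(U,J)=A_{m(w)}(U)\wedge D_w\Id(J).$$
In particular, the obstruction to lifting a point of $\Gamma P_{w-1}\EE^m$ to $\Gamma P_w\EE^m$ lies in $\pi_{-1}(\Gamma A_{m(w)}\wedge L_w)$.
\end{example}

\subsection*{A remark about localisation}
The derivatives of $\EE^m(U,-)$ are bounded below. So for highly connected $J$, all spaces in its fibre sequences from Theorem~\ref{t:principal} are simply connected, and localisation at $p$ preserves these sequences. Applying a functorial $p$-localisation and then $P_W$ therefore gives a map of towers $\EE^m\to\EE^m_{(p)}$ which localises each layer. The tower $\EE^m_{(p)}$ again has type $m$. This construction is natural for maps between the towers $\EE^m$.

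\section{Applications}\label{s:app}

We first construct sections of the towers of Example~\ref{x:E}, and then lift them to the join. Finally we show that the first correction term is necessary.

\subsection{Sections of the Sylow tower}

For any prime $p$ define
$$m_p(w)=q_p\sum_{i=0}^{h_p}\Big\lfloor\frac{w}{p^i}\Big\rfloor .$$
This is a type, and $m_p(w)\leq\lambda_pw$.

\begin{pro}\label{p:local}
The space $\Gamma\EE^{m_p}_{(p)}$ is non-empty.
\end{pro}

\begin{proof}
Write $m=m_p$, $q=q_p$, $h=h_p$ and $\PP=\EE^m_{(p)}$. Given a point of $\Gamma P_{w-1}\PP$, we show that the obstruction
$$o\in\pi_{-1}(\Gamma A_{m(w)}\wedge L_w)_{(p)}$$
to lifting it vanishes. There are three cases.

If $w$ is not a power of $p$, the group is zero by \eqref{e:AM}.

If $w=p^j$ with $j>h$, the definition of $h$ gives
$$m(w)\geq q(p+p^2+\dots+p^{h+1})\geq qr_p=n.$$
Each $T(\sigma)$ is non-empty and has at most $n$ elements. So $A_{m(w)}(T)\simeq0$, and the group is again zero.

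Finally let $w=p^j$ with $0\leq j\leq h$. The summand $i=j$ contributes $q$ to $m(w)$ and nothing to $m(a)$ for $a<w$. The other summands are superadditive, so $m(w)\geq m^-(w)+q$. Apply the second part of Proposition~\ref{p:lift} to $\HH=P_{w-1}\PP$. It shows that the $w$-th $k$-invariant factors through $\Omega^\infty\Sigma\Lambda_{m^-(w)}D_w\PP$. Hence $o$ lies in the image of
$$\pi_{-1}(\Gamma A_{m^-(w)}\wedge L_w)_{(p)}\longrightarrow\pi_{-1}(\Gamma A_{m(w)}\wedge L_w)_{(p)}.$$
This map is zero by Lemma~\ref{l:cycles}(3).
\end{proof}

Put $K=\lceil\lambda(n)\rceil\geq2$, and let $\ell$ be the type $\ell(w)=Kw$.

\begin{cor}\label{c:global}
The space $\Gamma\EE^\ell$ is non-empty.
\end{cor}

\begin{proof}
We have $m_p\leq\ell$ for every prime $p$; for $p\nmid n$ this holds because $\lambda_p<2$. So $\EE^{m_p}$ has type $\ell$, and Theorem~\ref{t:sylow}(2) gives a map $\EE^{m_p}\to\EE^\ell$. By Proposition~\ref{p:local}, $\Gamma\EE^\ell_{(p)}\neq\emptyset$ for every $p$.

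By Lemma~\ref{l:cycles}(1), each spectrum $\Gamma A_{Kw}\wedge L_w$ has finite homotopy groups, so it is the product of its localisations. Induction on $w$ with Theorem~\ref{t:principal} shows that
$$\Gamma P_w\EE^\ell\longrightarrow\prod_p\Gamma P_w\EE^\ell_{(p)}$$
is an equivalence. Take $w=W$.
\end{proof}

\subsection{Algorithms with few branchings}

\begin{thm}\label{t:upper}
We have $\tau_1(n)\leq K+1$.
\end{thm}

\begin{proof}
Let $Y=Y_{K+1}$. By Proposition~\ref{p:sections} we must find a section of $Y$. The finitely many spaces $Y(T(\sigma))$ are simply connected. By Theorem~\ref{t:calculus}(1) we can choose $W$ so that their maps to $P_W\Id(Y(T(\sigma)))$ are $(2n+1)$-connected. Since $|\K|$ has dimension at most $2n$, every section of $P_W\Id\circ Y$ lifts to $Y$. It therefore suffices to show that $\Gamma\GG\neq\emptyset$ for the tower
$$\GG(U,J)=P_W\Id(Y(U)*J).$$
Joining with $Y(U)$ commutes with the construction of $P_w$, so the layers of $\GG$ are $D_w\Id(Y(U)*J)$.

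Let $\PP\to\GG$ be the $\ell$-Sylow map. The map $Y\to\Delta_\infty$ induces $\GG\to\EE$. By Theorem~\ref{t:sylow}(2), the composite $\PP\to\EE$ factors through $\EE^\ell$. We shall lift the section from Corollary~\ref{c:global} along $\PP\to\EE^\ell$, one stage at a time.

Let $\Phi_w(U)$ be the fibre of $D_w\GG(U,\emptyset)\to D_w\EE(U,\emptyset)$. The fibre of $D_w\PP\to D_w\EE^\ell$ at $J=\emptyset$ is then $\Lambda_{Kw}\Phi_w$. By naturality in Theorem~\ref{t:principal}, the obstruction to lifting a point along
$$\Gamma P_w\PP\longrightarrow\Gamma P_{w-1}\PP\times_{\Gamma P_{w-1}\EE^\ell}\Gamma P_w\EE^\ell$$
lies in $\pi_{-1}\Gamma\Lambda_{Kw}\Phi_w$.

We have $\Phi_w(\emptyset)=0$, since $Y(\emptyset)=\Delta_\infty(\emptyset)$. For $U\neq\emptyset$,
$$\Phi_w(U)=\big(\partial_w\Id\wedge\widetilde{Y(U)}^{\wedge w}\big)_{h\Sigma_w}.$$
Here $\widetilde{Y(U)}$ is $(K+1)$-connective and $\partial_w\Id$ is $(1-w)$-connective. So all values of $\Phi_w$ are $(Kw+1)$-connective. By Lemma~\ref{l:conn}, $\Gamma\Lambda_{Kw}\Phi_w$ is $2$-connective, and every obstruction vanishes. Thus $\Gamma\PP$, and with it $\Gamma\GG$, is non-empty.
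\end{proof}

\subsection{The correction term is necessary}

\begin{thm}\label{t:lower}
For every prime $p\mid n$ we have $\tau_1(n)\geq\kappa_p-1$.
\end{thm}

\begin{proof}
Write $q=q_p$, $r=r_p$ and $m=\tau_1(n)+1$. Proposition~\ref{p:sections} and the map $Y_{m-1}\to\Delta_m$ give a section $y$ of $\Delta_m$. Its class in $G_m$ satisfies $\deg y=1$. So $m\geq q$ by Lemma~\ref{l:cycles}(2), which is Vassiliev's bound.

It remains to rule out the case $r>p$ and $m<q+q/p$. In that case $q\leq m<pq$ and $pm\leq N-1$, where $N=(p+1)q$. By Lemma~\ref{l:cycles}(2), there is a positive integer $c$ prime to $p$ such that
\begin{equation}\label{e:relation}
d\cdot y=c\cdot b_q\quad\text{in }G_m,\qquad d=c\binom nq .
\end{equation}
We apply a non-additive operation to this relation, and then separate the two sides by an Euler class.

\emph{The operation.} The simplices of $\Delta_\infty(U)$ of a given dimension form a commutative semigroup under termwise union, and every element is idempotent. For an integer combination $\xi=\sum c_s[s]$ of such simplices, let $\theta(\xi)$ be the coefficient of $x^p$ in the formal power series
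$$\prod_s(1+[s]x)^{c_s}.$$
Faces, degeneracies and direct images are semigroup homomorphisms. So $\theta$ is a natural map of simplicial sets $\ZZ[\Delta_m]\to\ZZ[\Delta_{pm}]\subseteq\ZZ[\Delta_{N-1}]$, and it induces a map of sets $\theta:G_m\to G_{N-1}$. By idempotence, $\theta(d[s])=\binom dp[s]$. Thus \eqref{e:relation} gives
\begin{equation}\label{e:theta}
\binom dp\,y=\theta(c\,b_q)\quad\text{in }G_{N-1}.
\end{equation}

\emph{The invariant.} Let $X=\Conf_{pq}\times\Conf_q$, with the two configurations $O_1$ and $O_2$ placed in disjoint open half-planes. Give the points of $O_1$ multiplicity $1$ and those of $O_2$ multiplicity $r-p$. This maps $X$ to a single stratum $Z\subseteq\Pol$.

The nerve of the subposet of $\K$ formed by the open simplices in $Z$ is a deformation retract of $Z$. On this subposet, $T$ is the local system of roots. Hence a section of a functor $\Phi$ restricts, naturally in $\Phi$ and up to homotopy, to a section of the flat bundle over $X$ with fibre $\Phi(O_1\sqcup O_2)$.

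The space $\Delta_{N-1}(O_1\sqcup O_2)$ is the boundary of the simplex on $O_1\sqcup O_2$. Let $Q$ be its quotient by the subcomplex of subsets not containing $O_1$. The complement of that subcomplex is the open star of the face $O_1$. This star is equivariantly homeomorphic to the product of the open simplex on $O_1$ with the boundary of the orthant $[0,\infty)^{O_2}$.

So $Q$ is the fibrewise one-point compactification of $V_{pq}\times V_q$, and the vertex $[O_1]$ is the zero section. The reduced free abelian group $\tilde\ZZ[Q]$ is a bundle of Eilenberg--Mac~Lane spaces $K(\ZZ,N-2)$. Restricting to $X$, projecting to $Q$ and reducing modulo $p$, we obtain a homomorphism
$$\iota:G_{N-1}\longrightarrow H^{N-2}(X;\mathbb F_p^{\sgn}).$$
The section $[O_1]$ of $\tilde\ZZ[Q]$ represents the Euler class $e=e(V_{pq})\times e(V_q)$. It is non-zero modulo $p$ by Theorem~\ref{t:conf} and the K\"unneth formula.

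\emph{The contradiction.} Since $m<pq$, no subset of size at most $m$ contains $O_1$. Hence $\iota(y)=0$.

On the other hand, $c\,b_q$ is a sum of vertices indexed by $c$ copies of each $q$-element subset of $\{1,\dots,n\}$. So $\theta(c\,b_q)$ is the sum, over all choices of $p$ different such indices, of the union of the corresponding sets of roots. The roots in $O_1$ are simple. A union therefore contains $O_1$ exactly when the $p$ sets partition $O_1$, and it then equals $O_1$. Consequently
$$\iota\big(\theta(c\,b_q)\big)=c^p\,\frac{(pq)!}{(q!)^p\,p!}\;e=c^p\prod_{i=1}^p\binom{iq-1}{q-1}\;e .$$
Each binomial coefficient is congruent to $1$ modulo $p$ by Lucas' theorem. So this class is non-zero, contradicting \eqref{e:theta}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The two inequalities are Theorems~\ref{t:upper} and~\ref{t:lower}. For $p\mid n$ the number $\kappa_p$ is an integer, and $\lambda_p<q_p\,p/(p-1)$. If $h_p\leq1$ then $\lambda_p=\kappa_p$. Otherwise
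$$\lambda_p-\kappa_p<\frac{q_p}{p(p-1)}\qquad\text{and}\qquad\frac{\lambda_p}{\kappa_p}<\frac{p^2}{p^2-1}\leq\frac43 .$$
The second estimate gives (3). The bound in the first is at most $2$ when $q_p\leq p^2$, which gives (2). For (4), we have $\kappa_2=\lambda_2=3\cdot2^{a-1}\geq6$ and $\lambda_3<9/2$.

For (1), note that $\kappa(n)\geq P$. We have $\lambda_p<p+2$ if $q_p=p$, and $\lambda_p<2q_p$ always. So the claim holds whenever every prime power $p^a\mid n$ with $a\geq2$ is at most $P/2$. This includes all square-free $n$.

For any constant $C$, the integers with $P\leq2C$ have density zero. Those divisible by some $p^a>C$ with $a\geq2$ have upper density at most the sum of the $p^{-a}$ over such prime powers. This sum tends to $0$ as $C\to\infty$. So the exceptions have density zero.
\end{proof}

\end{document}
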